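# Election and Mapping in Unidirectional Networks with a Near-Linear Number of Messages

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a *unidirectional network*, a node cannot answer along the link on which a message arrived. With two-way links, $O(m+n\log n)$ messages suffice to elect a leader among $n$ nodes joined by $m$ links. For strongly connected unidirectional networks of unknown size, the best worst-case bound has been $O(nm)$ since the 1980s, even when messages may be arbitrarily long. We close this gap up to a polylogarithmic factor. We give an asynchronous Las Vegas algorithm in which every node learns the entire network, and hence a leader, while each link carries $O(\log^3 n)$ long messages. Nodes need no estimate of $n$, and the scheduler may know all random choices. For synchronous networks we give a deterministic algorithm with $m+O(n\log n)$ messages, which is asymptotically optimal for comparison-based algorithms. The asynchronous algorithm assumes that each node knows its own in-degree. We show that this cannot be avoided: without it, election needs $\Omega(n^2)$ messages on networks with $O(n)$ links.

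## 1. Introduction

Most distributed algorithms depend on replies. A node tests a link and waits for an answer, or starts a broadcast and waits for an echo. When links are one-way, an answer may have to cross the whole network along a route that nobody knows yet.

This appears to make basic tasks much more expensive. Gallager, Humblet and Spira elect a leader in any two-way network with $O(m+n\log n)$ messages [GHS83]. For strongly connected unidirectional networks, the algorithms of Afek and Gafni use $O(nm)$ messages [GA84, AG94]. Forwarding everything in lock-step uses $O(Dm)$ long messages, where $D$ is the diameter, and this is again $\Theta(nm)$ in the worst case. The known lower bounds, $\Omega(m)$ and $\Omega(n\log n)$, are those of the two-way case.

We ask whether the extra factor of $n$ is necessary. We would like an algorithm with three properties:

1. (*Few messages*) Each link carries a polylogarithmic number of messages.
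2. (*No global knowledge*) Nodes know nothing about the size, diameter or shape of the network.
3. (*Certain termination*) Nodes halt, and their output is correct whatever the delays and random choices.

We know of no earlier algorithm for general unidirectional networks that has all three. Our main result (Theorem 6.3) is such an algorithm. It uses $O(m\log^3 n)$ messages, in expectation and with high probability, and it gives every node a complete map of the network. The message complexity of election in asynchronous unidirectional networks is therefore $m$, up to polylogarithmic factors.

The algorithm saves messages by waiting. A node that waits for all its in-neighbors can forward their news in a single message, but if all nodes on a cycle wait, they deadlock. We therefore keep a set of *deferred* links, on which nodes do not wait for fresh news. Every cycle that avoids these links is known to all the nodes on it, and they coordinate explicitly. At first every link is deferred. The main step halves the set of deferred links using only information from upstream, so it needs no replies. When no deferred link remains, every node knows the network.

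Two further results accompany this one. With a common clock, $m+O(n\log n)$ messages suffice deterministically (Theorem 7.2). Without a clock and without knowledge of in-degrees, $\Omega(nm)$ messages are necessary on some sparse networks (Theorem 8.3).

All our bounds count messages, and one message may describe the whole network. We do not improve the bit complexity of [AG94].

Section 2 fixes the model and Section 3 discusses earlier work. Section 4 shows how to communicate given a set of deferred links. Section 5 proves the *Descent Lemma*, which shrinks that set, and Section 6 combines the two. Sections 7 and 8 contain the synchronous algorithm and the lower bound. Section 9 lists the remaining questions.

## 2. Preliminaries

A *network* is a strongly connected simple digraph $G=(V,E)$ with $n\ge2$ nodes and $m$ links. A link $(u,v)$ carries messages from its *tail* $u$ to its *head* $v$. Nodes have distinct, totally ordered identifiers, and we identify a node with its identifier.

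Initially a node knows its identifier, an optional input, and one local port for each incoming and each outgoing link. It does not know who is at the other end of any link. A node *broadcasts* by sending the same message on all its outgoing links, which counts as one message per link.

Except in Section 7, the network is *asynchronous*. At least one node wakes spontaneously, and the others wake no later than when they first receive a message. A node acts only on waking or on receiving a message. Every message arrives after a finite delay chosen by an adversary, possibly out of order. Time is measured from the first wake-up, in units of the longest delay. Logarithms are to base 2.

In *election*, exactly one node must irrevocably declare itself leader. In *mapping*, every node must output $G$ together with all inputs, and halt. Mapping solves election, since the smallest identifier can be the leader. It also solves counting, all-to-all exchange of inputs, and the construction of spanning trees directed to and from the leader.

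## 3. Related Work

**Unidirectional networks.** Peterson [Pet82] and Dolev, Klawe and Rodeh [DKR82] elect a leader on a unidirectional ring with $O(n\log n)$ messages. Gafni and Korfhage obtain $O(m\log n)$ for Eulerian networks [GK84]. For general networks, Afek and Gafni give deterministic algorithms with $O(nm)$ messages and $O(nm+n^2\log n)$ bits [GA84, AG94]. Finn's algorithm, whose messages contain sets of identifiers, uses $O(nm)$ messages, and the phase algorithm uses $O(Dm)$ [Fin79, Tel00]. Kuhn and Oshman prove time lower bounds for directed networks with limited bandwidth [KO11].

**Two-way networks.** Election needs $\Omega(m)$ expected messages, even in synchronous two-way networks with long messages [KPP+15]. Deterministic comparison-based election needs $\Omega(n\log n)$ messages on synchronous rings [FL87]. Both bounds apply here, because a two-way link is a pair of one-way links. Asynchronous algorithms that are nearly optimal in both time and messages are known for two-way networks. They rely on knowledge of $n$ [KMPP21] or on replies [GT23].

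**Closure tests.** Our algorithms stop when a collection of local records shows that no link crosses its boundary in a given direction. A test of this kind underlies Finn's algorithm. Plyukhin and Agha apply one to uncoordinated snapshots in order to detect terminated actors [PA22]. Our concern is the cost of assembling a closed collection.

**Labels and decompositions.** Section 5 constructs a directed low-diameter decomposition in the sense of Bernstein, Nanongkai and Wulff-Nilsen [BNW22]; see also [BFHL25]. Their constructions remove both in-balls and out-balls. In our setting a node generally cannot tell that it lies in another node's in-ball, because that node is downstream of it.

We use instead the recursive random labels that Cohen, Fiat, Kaplan and Roditty defined for acyclic graphs [CFKR13]. The label construction, the lexicographic order and the logarithmic label length are theirs. We limit the range of each pivot by a truncated geometric radius, as Linial and Saks do in undirected graphs [LS93], and we add a stopping rule for short cycles. Repeating a decomposition on the edges that it cuts goes back at least to [AKPW95].

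**Radio networks.** Gąsieniec gives a nearly linear-time gossiping algorithm for directed radio networks [Gąs26]. Like Section 4, it uses strongly connected groups with an in-tree and an out-tree, arranged in an acyclic quotient. It counts rounds, and it assumes a common clock and knowledge of $n$.

## 4. Waiting Without Deadlock

### 4.1. Overview

Let $B\subseteq E$. We call the links of $B$ *deferred* and the other links *awaited*. The *blocks* of $B$ are the strongly connected components of $(V,E\setminus B)$.

Let $d_B(u,v)$ be the least number of deferred links on a path from $u$ to $v$. This function satisfies the triangle inequality. It need not be symmetric, and it can be zero for distinct nodes. Put
$$\mathrm{In}_B(v,k)=\{x\in V: d_B(x,v)\le k\}.$$

**Definition 4.1.** The set $B$ is *installed* if every node knows its in-neighbors, which of its incoming links are deferred, the nodes of its block, and the awaited links inside its block.

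For example, $B=E$ is installed once nodes know their in-neighbors, since all its blocks are singletons. At the other extreme, $B=\emptyset$ is installed only if every node knows $G$.

We now show that when $B$ is installed, three broadcasts per node move information across any number of awaited links.

### 4.2. Sweeps

Let $B$ be installed. The *root* of a block is its smallest node. Using a fixed rule, all members of a block compute the same two spanning trees of awaited links in the block. One is an in-tree directed toward the root, and the other is an out-tree directed away from it.

Each node $v$ enters a *sweep* holding a set $K(v)$, and takes three steps.

1. It broadcasts $\mathtt{old}(K(v))$.
2. It waits for $\mathtt{old}$ from every in-neighbor, for $\mathtt{down}$ on every awaited link from another block, and for $\mathtt{up}$ from each of its children in the in-tree. It adds the contents of these messages to $K(v)$ and broadcasts $\mathtt{up}(K(v))$.
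3. Unless it is the root, it waits for $\mathtt{down}$ from its parent in the out-tree and adds the contents to $K(v)$. It then broadcasts $\mathtt{down}(K(v))$.

Every message names its sender and its sweep. Early messages are buffered, and messages that a node does not wait for are ignored. Thus the contents of all messages are independent of the delays.

### 4.3. Basic Properties

**Lemma 4.2.** If all nodes enter a sweep, then all finish it within $O(n)$ time after the last one enters.

*Proof.* All $\mathtt{old}$ messages are sent without waiting. The awaited links between different blocks form an acyclic graph on the blocks, so we may consider the blocks in topological order.

Suppose all blocks before $S$ have finished. One time unit later, the members of $S$ have all the messages they need from outside $S$. The $\mathtt{up}$ messages then travel along the in-tree to the root, and the $\mathtt{down}$ messages travel along the out-tree. This takes $O(|S|)$ time. Summing over the blocks gives the bound. ∎

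**Lemma 4.3.** After $k+1$ consecutive sweeps, every node $v$ holds everything that was initially held by a node of $\mathrm{In}_B(v,k)$.

*Proof.* Consider one sweep. The root of a block $S$ obtains the starting sets of all members of $S$ and of their in-neighbors. It also obtains the final set of every block with an awaited link into $S$. All members of $S$ finish with the root's set.

By induction along a path, one sweep therefore carries information along any path in which only the first link may be deferred. A path with at most $k$ deferred links is a concatenation of at most $k+1$ such paths. ∎

## 5. Descent Lemma

To shrink $B$, we give each node a label from a totally ordered set and defer only the links along which the label decreases. Three things are needed. Awaited links must stay awaited, each deferred link must have a good chance of becoming awaited, and each node must be able to compute its new block from what it sees upstream.

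Throughout this section $B$ is fixed, and we write $d$ and $\mathrm{In}$ for $d_B$ and $\mathrm{In}_B$.

### 5.1. Labels

Let $\ell\ge1$ be an integer parameter, and put
$$q=\frac1{8\ell},\qquad r=8\ell^2 .$$
Each node $x$ independently makes three independent *draws*:

- a *priority*, uniform in $\{1,\dots,4^\ell\}$, with ties broken by identifier;
- a radius $a(x)\in\{0,\dots,r\}$, with $\Pr[a(x)\ge j]=(1-q)^j$ for $0\le j\le r$;
- a radius $b(x)$, uniform in $\{r+1,\dots,2r\}$.

We say that $x$ *captures* $y$ if $d(x,y)\le a(x)$, and that $y$ *returns to* $x$ if $d(y,x)\le b(x)$. We say that $x$ *passes* $y$ if $x$ captures $y$ and $y$ does not return to $x$.

Every node captures itself and returns to itself, so no node passes itself. Moreover, two nodes cannot pass each other. If $x$ passes $y$, then $d(y,x)>b(x)>r\ge a(y)$, so $y$ does not capture $x$.

**Definition 5.1.** The *label* $\lambda(v)=(c_1,c_2,\dots)$ is the sequence of *pivots* obtained as follows. Let $U_0=V$. For $i=1,2,\dots$:

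1. let $c_i$ be the node of highest priority in $U_{i-1}$ that captures $v$;
2. if $v$ returns to $c_i$, stop;
3. otherwise let $U_i=\{y\in U_{i-1}: c_i\text{ passes }y\}$.

The node $v$ belongs to every set $U_i$ that is formed, so the next pivot always exists. Since $c_i\notin U_i$, the pivots are distinct and the process stops. Notice that $U_i$ depends on $v$ only through $c_1,\dots,c_i$.

Labels are compared lexicographically. A pivot of higher priority is larger, and a proper prefix is smaller than its extensions. A link $(u,v)$ is a *descent* if $\lambda(u)>\lambda(v)$. Let $B'$ be the set of descents.

**Lemma 5.2.** If $(u,v)$ is a descent, then some pivot $x$ of $\lambda(u)$ satisfies one of the following:

- (A) $x$ captures $u$ but does not capture $v$;
- (B) $v$ returns to $x$ but $u$ does not.

Consequently $B'\subseteq B$.

*Proof.* Suppose the labels first differ at a position $i$ that both of them have. Their $i$-th pivots are chosen from the same set $U_{i-1}$, and the pivot $x$ of $u$ has the higher priority. As $x$ was not chosen for $v$, it does not capture $v$. This is (A).

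Otherwise $\lambda(v)$ is a proper prefix of $\lambda(u)$. At the last pivot $x$ of $\lambda(v)$, the process stops for $v$ and continues for $u$. This is (B).

If $(u,v)$ is awaited, then $d(x,v)\le d(x,u)$ and $d(u,x)\le d(v,x)$ for every $x$, so neither case can occur. ∎

### 5.2. Few Descents

By Lemma 5.2, only the pivots of $u$ can cause a descent on a link out of $u$. We first show that there are few of them.

**Lemma 5.3.** Suppose $n\le2^{\ell-2}$, and replace the priority order by a uniformly random order of $V$, independent of the radii. Then $\mathbb E\,|\lambda(v)|\le\ell$ for every $v$.

*Proof.* Fix all radii. Let $W_i$ be the set of nodes in $U_i$ that capture $v$, and let $W_i=\emptyset$ if the label has at most $i$ pivots. Then $c_{i+1}$ is the highest node of $W_i$.

Condition on the values of $c_1,\dots,c_i$, and suppose the process has not stopped. These values determine $W_0,\dots,W_i$, and the condition says that $c_j$ is highest in $W_{j-1}$ for each $j\le i$. Since $W_i\subseteq W_{j-1}\setminus\{c_j\}$ for each such $j$, the condition is invariant under permuting the priorities within $W_i$. Hence $c_{i+1}$ is uniform in $W_i$.

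Every node of $W_{i+1}$ is a node of $W_i$ that $c_{i+1}$ passes. At most $\binom{|W_i|}{2}$ ordered pairs $(x,y)$ of nodes of $W_i$ have $x$ passing $y$. So the conditional expectation of $|W_{i+1}|$ is at most $|W_i|/2$.

It follows that $\Pr[|\lambda(v)|>i]\le\mathbb E|W_i|\le n2^{-i}$, and
$$\mathbb E\,|\lambda(v)|\le\sum_{i\ge0}\min\{1,\,2^{\ell-2-i}\}=\ell .\qquad∎$$

**Lemma 5.4 (Descent Lemma).** If $n\le 2^{\ell-2}$, then each link is a descent with probability at most $1/2$.

*Proof.* The probability that some two nodes draw the same priority is at most $\binom n2 4^{-\ell}\le1/8$. If ties were broken uniformly at random, the priority order would be uniform, and nothing would change when there is no tie. It therefore suffices to prove the bound $3/8$ for a uniform order.

Fix a link $(u,v)$. Call $x$ *guilty* if it is a pivot of $\lambda(u)$ and satisfies (A) or (B). We bound the probability that a given node $x$ is guilty, in terms of $\delta=d(x,u)$.

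*Case 1: $\delta\ge r$.* A pivot of $u$ captures $u$, so $x$ is guilty only if $a(x)=r$. This has probability $(1-q)^r\le e^{-\ell}$.

*Case 2: $\delta<r$.* Fix the priority order and the radii of all nodes other than $x$. Compare any two values of the pair $(a(x),b(x))$ with $a(x)\ge\delta$. The same nodes capture $u$ for both values. Steps 2 and 3 of Definition 5.1 use only the radii of the current pivot. So the two constructions of $\lambda(u)$ agree until $x$ is chosen, and $x$ is chosen in both or in neither.

Thus the event that $x$ is a pivot of $u$ has the form $F_x\cap\{a(x)\ge\delta\}$, where $F_x$ is independent of $(a(x),b(x))$.

If (A) holds, then $\delta\le a(x)<d(x,v)\le\delta+1$, so $a(x)=\delta$. Because $\delta<r$, we have $\Pr[a(x)=\delta\mid a(x)\ge\delta]=q$.

If (B) holds, then $d(v,x)\le b(x)<d(u,x)\le d(v,x)+1$, so $b(x)=d(v,x)$. This has probability at most $1/r$, independently of $a(x)$. Hence
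$$\Pr[x\text{ is guilty}]\le\Bigl(q+\frac1r\Bigr)\Pr[x\text{ is a pivot of }u].$$

Now sum over $x$. By Lemmas 5.2 and 5.3, the probability of a descent is at most
$$ne^{-\ell}+\Bigl(q+\frac1r\Bigr)\ell\ \le\ \frac14\Bigl(\frac2e\Bigr)^{\ell}+\frac18+\frac1{8\ell}\ \le\ \frac38 .$$
The last step uses $\ell\ge3$, which follows from $n\ge2$. ∎

### 5.3. Computing the New Blocks

The *snapshot* of a node consists of its identifier, its input, its draws, and the list of its incoming links, each marked as deferred or awaited. The next lemma holds for all $n$, all $\ell$ and all draws.

**Lemma 5.5.** If every node $v$ holds the snapshots of a superset of $\mathrm{In}(v,6r)$, then $B'$ can be installed without communication.

*Proof.* First, the new block of $v$ lies in $\mathrm{In}(v,3r)$. Labels do not decrease along links outside $B'$, so all nodes in a block of $B'$ have the same label. Let $w$ be in the block of $v$, and let $c$ be the last pivot of their common label. Then $w$ returns to $c$ and $c$ captures $v$, so $d(w,v)\le b(c)+a(c)\le3r$.

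Second, $v$ knows the short distances near it. Let $k\le2r$ and $y\in\mathrm{In}(v,4r)$. A path to $y$ with at most $k$ deferred links lies entirely in $\mathrm{In}(v,6r)$, and each of its links is listed in the snapshot of its head. So $v$ can compute $\mathrm{In}(y,k)$ exactly. In the same way it can compute $\mathrm{In}(v,3r)$.

Third, $v$ can compute $\lambda(w)$ for every $w\in\mathrm{In}(v,3r)$. The set $C$ of nodes that capture $w$ lies in $\mathrm{In}(w,r)\subseteq\mathrm{In}(v,4r)$, so $v$ can determine it. The label of $w$ depends only on the priorities in $C$ and on which nodes of $C$ capture and return to which others; note that $w\in C$. Each of these relations is a test $x\in\mathrm{In}(y,k)$ with $y\in C$ and $k\le2r$.

Hence $v$ knows which links inside $\mathrm{In}(v,3r)$ are descents. This set contains all in-neighbors of $v$. By the first step, the new block of $v$ is the strongly connected component of $v$ in this set once the descents are removed. ∎

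## 6. Asynchronous Mapping

The Descent Lemma requires $\ell\ge\log n+2$, and the nodes do not know $n$. However, a smaller $\ell$ does no harm, because Lemmas 5.2 and 5.5 still hold. We can therefore let $\ell$ increase by one at each step.

**Algorithm 1** (code for a node $v$).

On waking, broadcast the identifier and wait for one identifier from each incoming link. This installs $B_1=E$. Then execute *levels* $\ell=1,2,\dots$ as follows.

1. Make fresh draws with parameter $\ell$. Let $K(v)$ contain only the snapshot of $v$ with respect to $B_\ell$.
2. Perform $48\ell^2+1$ sweeps with respect to $B_\ell$.
3. If no snapshot in $K(v)$ lists a deferred link, output the network and inputs described by $K(v)$, and halt.
4. Otherwise install $B_{\ell+1}=B_\ell'$ as in Lemma 5.5.

The algorithm communicates only by broadcasts, so a node need not even know its out-degree.

**Lemma 6.1.** Suppose all nodes enter level $\ell$ with $B_\ell$ installed. If $B_\ell=\emptyset$, then all nodes halt in this level with the correct output. Otherwise all nodes enter level $\ell+1$ with $B_{\ell+1}$ installed.

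*Proof.* By Lemma 4.2, all nodes complete step 2. By Lemma 4.3, each $v$ then holds the snapshots of $\mathrm{In}_{B_\ell}(v,6r)$, where $r=8\ell^2$.

If $B_\ell=\emptyset$, all distances are zero by strong connectivity. Every node then holds all snapshots and halts.

Otherwise, fix $v$ and take a walk to $v$ that begins with a deferred link. The head of the last deferred link on this walk has distance zero to $v$. So $v$ holds a snapshot listing a deferred link, and does not halt. Lemma 5.5 now applies. ∎

**Corollary 6.2 (Safety).** For all draws and all delays, Algorithm 1 never deadlocks and never gives a wrong output.

*Proof.* By strong connectivity, the initial broadcasts wake every node, and every node enters level 1. Apply Lemma 6.1 inductively. ∎

**Theorem 6.3.** Algorithm 1 solves mapping, and hence election, in every asynchronous unidirectional network. It halts with probability 1. Each link carries $O(\log^3 n)$ messages and the running time is $O(n\log^3 n)$. These bounds hold in expectation, and with probability at least $1-n^{-c}$ for any fixed $c$, even if the adversary knows all draws in advance.

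*Proof.* The sequence $B_1\supseteq B_2\supseteq\cdots$ is determined by the network and the draws, and does not depend on the delays. Let $L$ be the first level with $B_L=\emptyset$, and put $B_\ell=\emptyset$ for $\ell>L$. By Lemma 6.1, all nodes halt in level $L$. The number of broadcasts made by each node is
$$1+\sum_{\ell=1}^{L}3(48\ell^2+1)=O(L^3).$$
All nodes enter level 1 within $O(n)$ time, so by Lemma 4.2 the total time is $O(nL^3)$.

Let $\ell_0=\lceil\log n\rceil+2$. For $\ell\ge\ell_0$, the Descent Lemma and the inclusion $B_{\ell+1}\subseteq B_\ell$ give $\mathbb E\bigl[\,|B_{\ell+1}|\mid B_\ell\,\bigr]\le|B_\ell|/2$. Therefore, for every $k\ge0$,
$$\Pr[L>\ell_0+k]\le\mathbb E\,|B_{\ell_0+k}|\le m2^{-k}\le n^22^{-k}.$$
Taking $k=\lceil(c+2)\log n\rceil$ gives the high-probability bound. The same geometric tail shows that $L$ is finite with probability 1 and that $\mathbb E[L^3]=O(\log^3n)$. ∎

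By the $\Omega(m)$ bound of [KPP+15], the total of $O(m\log^3n)$ messages is optimal up to the factor $\log^3 n$. A message contains at most one snapshot per node. With identifiers and inputs of $O(\log n)$ bits, its length is $O(m\log n)$ bits with high probability.

## 7. Synchronous Mapping

Suppose now that all nodes start together and communicate in synchronous rounds. A node can then recognize that a link is silent, and this allows a cheaper, deterministic algorithm. It merges trees in the manner of [GHS83] and breaks symmetry with the local-maximum rule of [Pet82, DKR82].

### 7.1. Pointer Forests

In the first round, each node $u$ sends $(u,p)$ on each outgoing port $p$. The *record* of a node consists of its identifier, its input, its out-degree, and the pairs it received.

The records of a set $T$ determine the subgraph induced by $T$, with its port numbers. They also determine which ports of nodes in $T$ lead out of $T$, namely those that appear in no record of $T$.

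Each node has a *pointer*, which is either one of its outgoing ports or is empty. A node with an empty pointer is a *root*. The pointers will never form a cycle, so they divide $V$ into trees. Let $T(z)$ be the tree of the root $z$. Initially every node is a root.

A *collection* of length $s$ lasts $s$ rounds. In its first round, each non-root notifies its parent by sending along its pointer. In the later rounds, a non-root that has the reports of all its children sends one report to its parent. The report contains its own data and all the data it received. A collection uses at most $2n$ messages. If $|T(z)|\le s$, then $z$ receives the reports of all its children, and so obtains the data of all of $T(z)$.

### 7.2. Merging Trees

**Algorithm 2.** Phase $i=0,1,\dots$ uses $s=\lceil(3/2)^i\rceil$ and lasts $6s$ rounds.

1. Collect the records. A root $z$ is *active* if it receives all reports and $|T(z)|\le s$.
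   - If $z$ is active and no link leaves $T(z)$, then $T(z)=V$ by strong connectivity. The root sends the map along a spanning out-tree. Each node forwards it, outputs it, and halts.
   - Otherwise an active root $z$ chooses a simple path $P(z)$ that starts at $z$, stays inside $T(z)$, and leaves $T(z)$ on its last link. Such a path exists by strong connectivity. Let $f(z)\ne z$ be the root of the tree that this link enters.
2. Perform two *exchanges*. In an exchange, each active root $z$ routes a message along $P(z)$, for which $s$ rounds are reserved. A collection then delivers the message to $f(z)$, provided that $f(z)$ is active. In the first exchange, $z$ sends its identifier. In the second, it sends its identifier and says whether it received a smaller one in the first.
3. An active root $z$ *stays* if there are active roots $x$ and $y$ with
$$f(x)=y,\qquad f(y)=z,\qquad x<y,\qquad z<y .$$
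It can decide this from the second exchange. Every other active root $z$ *leaves*. It routes a message along $P(z)$ that sets the pointer of each link's tail to that link.

**Lemma 7.1.** After each phase that does not end the algorithm, the pointers are acyclic, and at most half of the active roots have stayed.

*Proof.* A tree whose root does not leave keeps its pointers. In a tree whose root $z$ leaves, the pointers lead from every node to $P(z)$, and then along $P(z)$ into the old tree of $f(z)$. A pointer cycle would therefore give a cycle of $f$ made of leaving roots.

Such a cycle has length at least two. Let $y$ be its largest root. Both neighbors of $y$ on the cycle are smaller than $y$, so $f(y)$ stays, a contradiction.

For the count, choose witnesses $x,y$ for each staying root $z$. Since $f$ is a function, different staying roots have different $y$ and different $x$. Every chosen $x$ satisfies $x<f(x)$, and every chosen $y$ satisfies $y>f(y)$. So all the witnesses are distinct active roots, and there are two for each staying root. ∎

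**Theorem 7.2.** In synchronous unidirectional networks with simultaneous start, Algorithm 2 solves mapping deterministically with $m+O(n\log n)$ messages in $O(n)$ rounds. It uses no knowledge of $n$.

*Proof.* Let $k_i$ be the number of roots at the start of phase $i$. The tree of an inactive root has more than $s$ nodes, so Lemma 7.1 gives
$$k_{i+1}\le n(2/3)^i+k_i/2 .$$
Since $k_0=n$, induction yields $k_i\le6n(2/3)^i$. Acyclic pointers always leave at least one root, so phase $i$ starts only if $(3/2)^i\le6n$. Hence the algorithm ends within $O(\log n)$ phases, whose lengths sum to $O(n)$. The final distribution of the map takes fewer than $n\le s$ rounds, during which no other messages are sent.

The first round costs $m$ messages. Each phase has at most three collections and three traversals of the paths $P(z)$. These paths have at most $n$ links in total, because all their links have distinct tails. A phase therefore costs $O(n)$ messages, and distributing the map costs $n-1$. ∎

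Algorithm 2 only compares and forwards identifiers. By [KPP+15] and [FL87], both terms of its bound are necessary, up to constant factors, for such algorithms.

## 8. Unknown In-Degrees

Algorithm 1 uses the in-degree once, when a node waits for the identifiers of its in-neighbors. We now show that no asynchronous algorithm of similar cost can do without it.

In this section a node knows its identifier and its outgoing ports, but discovers an incoming link only when a message arrives on it. Fix an asynchronous election algorithm for this model that has no knowledge of $n$. It may be randomized and may send long messages. We require that it never elects two leaders, and that it elects one with probability 1.

### 8.1. The Networks

Fix $k\ge1$. For a word $w\in\{\mathsf a,\mathsf b\}^j$ with $0\le j\le k$, the network $G_w$ has nodes $a_1,\dots,a_k$, $b_1,\dots,b_k$ and $u_1,\dots,u_{j+1}$. It contains the two paths
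$$a_1\to\dots\to a_k\to u_1,\qquad b_1\to\dots\to b_k\to u_1 .$$
Each $u_i$ has two outgoing ports, whose heads are as follows.

| | port 1 | port 2 |
|---|---|---|
| $i\le j$ and $w_i=\mathsf a$ | $a_1$ | $u_{i+1}$ |
| $i\le j$ and $w_i=\mathsf b$ | $u_{i+1}$ | $b_1$ |
| $i=j+1$ | $a_1$ | $b_1$ |

Every $G_w$ is strongly connected. The last node $u_{j+1}$ is the only one with links to both $a_1$ and $b_1$. Neither $a_1$ nor $b_1$ can recognize it alone, and each needs $k$ messages to report to the rest of the network.

Fix an identifier and a random tape for each of the $3k+1$ node names. We define a partial execution $X_w$ in which $u_{|w|+1}$ remains asleep and the messages to it are withheld, while all other messages have been delivered. Among the permitted deliveries, the oldest message always goes first.

For the empty word, wake all $a_i$ and $b_i$, and deliver all messages not addressed to $u_1$. For $|w|=j<k$, extend $X_w$ to $X_{w\mathsf a}$ in three steps.

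1. Wake $u_{j+1}$ and deliver the messages withheld from it.
2. Deliver its messages on port 1 to $a_1$. Then deliver messages along $a_1\to\dots\to a_k$ until these links are empty.
3. Continue delivering until only messages on port 2 of $u_{j+1}$ remain.

Define $X_{w\mathsf b}$ symmetrically. As nodes do not know their in-degrees, $X_w$ is a partial execution of $G_{w'}$ whenever $w$ is a prefix of $w'$.

We may assume that every $X_w$ is finite with probability 1. Otherwise, by withholding for long enough, the adversary forces an arbitrarily large expected cost.

### 8.2. The Lower Bound

**Lemma 8.1.** The identifiers can be chosen so that, with probability 1, no leader is elected in any $X_w$.

*Proof.* Take two assignments with disjoint sets of identifiers, and suppose both fail. Then there are words $w,w'$ of length $k$ such that a leader is elected with positive probability in $X_w$ under the first assignment, and in $X_{w'}$ under the second.

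Take the disjoint union of $G_w$ and $G_{w'}$. Redirect the two links out of each copy of $u_{k+1}$ to the nodes $a_1,b_1$ of the other copy. The result is strongly connected. Both partial executions can be run in it independently, because both copies of $u_{k+1}$ stay asleep. So two leaders are elected with positive probability, a contradiction. ∎

Fix such identifiers. Call the extension from $X_w$ to $X_{w\mathsf a}$ *expensive* if $a_k$ sends a message during step 2, and define this likewise for $\mathsf b$. The path was empty before that step, so an expensive extension uses at least $k$ messages.

**Lemma 8.2.** For every $w$ with $|w|<k$, with probability 1 at least one of the two extensions of $X_w$ is expensive.

*Proof.* Suppose neither is. In $G_w$, run $X_w$, then step 1, then step 2 of the $\mathsf a$-extension, and then step 2 of the $\mathsf b$-extension. The last two parts involve disjoint sets of receiving nodes, so each runs exactly as it does in its own extension.

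Neither $a_k$ nor $b_k$ sends anything in these parts. At the end, all nodes of $G_w$ are awake and no message is in transit. By Lemma 8.1 there is no leader, and no node will act again. A correct algorithm reaches such a state with probability 0. ∎

**Theorem 8.3.** If nodes do not know their in-degrees, then for every $k$ there is a network with $n=3k+1$ nodes and $m=4k+2$ links on which the algorithm can be forced to send at least $k^2/2=\Omega(nm)$ messages in expectation.

*Proof.* Choose $w\in\{\mathsf a,\mathsf b\}^k$ uniformly, independently of the random tapes. By Lemma 8.2, each of the $k$ extensions leading to $X_w$ is expensive with probability at least $1/2$. So $X_w$ uses at least $k^2/2$ messages in expectation, and some fixed word $w$ attains this bound. Complete $X_w$ to an execution of $G_w$ by delivering all remaining messages. ∎

## 9. Conclusion and Future Work

When messages may be long and nodes may use randomness, one-way links raise the message complexity of election by at most a polylogarithmic factor. Algorithm 1 has the three properties listed in the introduction:

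1. *It sends few messages.* Each node makes $O(\log^3n)$ broadcasts.
2. *It needs no global knowledge.* A node uses only its identifier and its in-degree, and Theorem 8.3 shows that the in-degree is needed.
3. *Its termination is certain.* Randomness affects the cost but never the output.

Three questions remain open. The first is whether a deterministic asynchronous algorithm can use a near-linear number of messages. Randomness enters Algorithm 1 only through the labels, while Algorithm 2 depends on recognizing silence. The second concerns time. A sweep may follow a long chain of awaited links, so we obtain time nearly linear in $n$, whereas lock-step forwarding takes time $O(D)$. The third is whether a near-linear number of messages suffices when each message has $O(\log n)$ bits.
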